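\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Meromorphic discs and aspherical exact Lagrangians in log Calabi--Yau varieties}
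\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the affine complement of a simple normal crossings anticanonical divisor with a zero-dimensional stratum. We prove that every closed, orientable, aspherical exact Lagrangian in $X$ is homeomorphic to a flat manifold. If instead $X$ is a smooth affine variety which contains an open algebraic torus and is not covered by affine lines, such as a smooth affine cluster variety, then the Lagrangian is homeomorphic to a torus. Both results hold in every dimension. The proofs count discs with prescribed poles. These counts are central in the group ring of the Lagrangian, and the traces of their products count rational curves. In the first setting they embed the Gross--Siebert mirror algebra in the centre of the group ring.
\end{abstract}
\maketitle

\section{Introduction}

Fix a smooth connected complex projective variety $M$ of dimension $n\ge2$ and a simple normal crossings divisor $\D=D_1+\dots+D_\ell$ which is the support of an effective ample divisor. The affine variety $X=M\setminus\D$ is an exact symplectic manifold, and one would like to know which closed manifolds occur in it as exact Lagrangians. We call $(M,\D)$ \emph{log Calabi--Yau} if $K_M+\D\sim0$, and say that it has \emph{maximal boundary} if $\D$ has a zero-dimensional stratum. Mirror symmetry predicts that such an $X$ is fibred by Lagrangian tori and that exact tori give torus charts on its mirror. We show that, up to finite covers, tori are the only orientable aspherical exact Lagrangians in $X$.

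Ganatra and Pomerleano \cite{GP} proved a statement of this kind for the threefolds $\{uv=f(x_1,x_2)\}\subset\C^2\times(\C^*)^2$ with connected discriminant. They constructed a quasi-dilation in symplectic cohomology and combined it with 3-manifold topology and an explicit computation of $SH^0(X)$. In an aspherical Lagrangian, a quasi-dilation accounts for one virtually central infinite cyclic subgroup of the fundamental group. Our task is to find $n$ independent ones.

The first part of the paper is a general construction. Let $B(\Z)$ be the set of possible contact vectors of a holomorphic disc with $\D$. Let $Q\subset X$ be a closed exact Lagrangian with fundamental group $\pi$, and suppose for now that $Q$ is spin. For $v\in B(\Z)$ we count discs with boundary on $Q$ which meet $\D$ at one point, with contact $v$. This gives a central element $W_v\in\Z[\pi]$. Let $\tau\colon\Z[\pi]\to\Z$ be the coefficient of the identity. We call $Q$ \emph{essential} if its fundamental class is non-zero in $H_n(\pi;\QQ)$. Orientable aspherical manifolds are essential.

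\begin{thm}[See Theorem \ref{thm:trace}]\label{i:trace}
Suppose that $X$ is not covered by affine lines and that $Q$ is essential and spin. Then $\tau(W_{v_1}\cdots W_{v_k})$ is the number of maps $f\colon\PP^1\to M$ with $(K_M+\D)\cdot f=0$ which meet $\D$ at $k$ fixed points, with contacts $v_1,\dots,v_k$, and send $\infty$ to a fixed general point.
\end{thm}

In the log Calabi--Yau case these numbers are also the traces of products of theta functions $\vartheta_v$ in the mirror algebra $R$ of Gross and Siebert \cite{GS1}, with the curve class variables set to $1$.

\begin{thm}[See Theorem \ref{thm:embed}]\label{i:embed}
Let $(M,\D)$ be log Calabi--Yau with maximal boundary, and let $Q$ be essential and spin. Then $\vartheta_v\mapsto W_v$ is an injective ring homomorphism from $R$ to the centre of $\QQ[\pi]$.
\end{thm}

In particular every exact Lagrangian torus gives a dominant map from an algebraic torus to the mirror. The rest of the paper applies these results to Lagrangian embeddings, where no spin hypothesis is needed. Our main results are the following two theorems.

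\begin{thm}\label{i:flat}
Let $(M,\D)$ be log Calabi--Yau with maximal boundary. Every closed, orientable, aspherical exact Lagrangian in $X$ is homeomorphic to a flat manifold and has vanishing Maslov class.
\end{thm}

\begin{thm}\label{i:torus}
Let $X$ be a smooth affine variety which contains $(\C^*)^n$ as a Zariski dense open subset and is not covered by affine lines. Every closed, orientable, aspherical exact Lagrangian in $X$ is homeomorphic to $T^n$.
\end{thm}

The condition on affine lines holds whenever the invariant volume form of the torus extends holomorphically over $X$. So Theorem \ref{i:torus} applies to smooth affine cluster varieties, to all the varieties studied by Keel and Yu \cite{KY}, and to smooth conic bundles $\{uv=f\}$ over $(\C^*)^{n-1}$. In dimension three we can drop asphericity.

\begin{cor}\label{i:three}
Let $n=3$ and let $Q\subset X$ be a closed orientable exact Lagrangian which is not a connected sum of spherical space forms and copies of $S^1\times S^2$.
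\begin{enumerate}
\item If $(M,\D)$ is log Calabi--Yau, then $Q$ is Seifert fibred.
\item If moreover the boundary is maximal, then $Q$ is diffeomorphic to a flat manifold.
\item If $X$ is as in Theorem \ref{i:torus}, then $Q$ is diffeomorphic to $T^3$.
\end{enumerate}
\end{cor}

\begin{rem}
Exactness is needed, since $S^1\times\Sigma_g$ has a Lagrangian embedding in every six-dimensional Darboux ball. Without the Calabi--Yau condition these products also occur as exact Lagrangians, and connected sums of copies of $S^1\times S^2$ occur in conic bundles over $(\C^*)^2$; see \cite{GP}. Every flat manifold $T^n/\Gamma$ is exact in $(\C^*)^n/\Gamma$, but the natural compactifications of this variety are orbifolds. We do not know whether a flat manifold other than the torus occurs in Theorem \ref{i:flat}, or whether maximality of the boundary can be dropped.
\end{rem}

\subsection*{Related work}
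Viterbo and Eliashberg excluded negatively curved Lagrangians from uniruled projective manifolds of dimension at least three \cite[Theorem 1.7.5]{EGH}. Dilations and their variants restrict aspherical exact Lagrangians in \cite{SS,GP,Li}. For conic bundles, \cite{GP} also excludes spherical summands, which our method does not see. The use of discs through a point of the Lagrangian to produce finite conjugacy classes goes back to Fukaya \cite{Fu}. Theorem \ref{i:trace} is a logarithmic counterpart of Tonkonog's formula for the periods of the potential of a monotone torus \cite{To}.

Lemma \ref{lem:local} is an analytic version of Drinfeld's structure theorem for formal loop spaces \cite{Dr}. Budur \cite{Bu} uses that theorem to define a product by colliding poles, and \S\ref{sec:collide} is the analogous construction for discs. Theorem \ref{i:embed} requires the trace pairing on $R$ to be non-degenerate. Keel and Yu proved non-degeneracy over the ring of curve classes when $X$ contains an open torus \cite{KY}, and we borrow their triangularity argument for Theorem \ref{i:torus}. Budur proved it when the mirror is smooth. We prove what we need in \S\ref{sec:inj}, by an argument modelled on Frobenius splitting \cite{MR}. Theorems \ref{i:embed} and \ref{i:flat} rely on results of Gross--Siebert \cite{GS2} and Johnston \cite{Jo}, recalled in \S\ref{sec:theta}. Theorems \ref{i:trace} and \ref{i:torus} do not.

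\subsection*{Conventions}
Lagrangians are closed, connected and oriented. After blowing up strata, we assume that all intersections of the $D_i$ are connected. We fix a very ample $A=\sum\kappa_iD_i$ with all $\kappa_i>0$ and embed $M\subset\PP^m$ so that $A$ is cut out by the hyperplane at infinity. Thus $X=M\cap\C^m$. We write $\omega$ for the Fubini--Study form in which lines have area $1$, and $\theta$ for its standard primitive on $X$. The Liouville completion of $X$ does not depend on these choices \cite[\S3.1]{GP}, and the Liouville flow moves any closed exact Lagrangian of the completion into $X$. So we always assume that $\theta|_Q$ is exact.

\section{Meromorphic discs}

\subsection{Contact data}
Put $\cT=T_M(-\log\D)$. Let $B\subset\R^\ell_{\ge0}$ be the cone complex of vectors $v$ with $\bigcap_{v_i>0}D_i\ne\emptyset$. Let $B(\Z)$ be its set of integral points, and put $d(v)=\sum\kappa_iv_i$.

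\begin{defn}
A \emph{configuration} $P$ is a finite set of points $p_j\in\C$, called punctures, with labels $v_j\in B(\Z)\setminus\{0\}$. A map $u$ to $M$ has \emph{type $P$} if it meets $\D$ only at the punctures, is holomorphic near them, and satisfies $u^*D_i=\sum_j(v_j)_i\,p_j$ for all $i$.
\end{defn}

Near a puncture $p$ with label $v$, in coordinates adapted to $\D$, such a map has components $(z-p)^{v_i}e^{g_i(z)}$ for $v_i>0$. The $g_i$ and the other components are arbitrary holomorphic functions. Hence the holomorphic maps of type $P$ on a disc form a complex Banach manifold, whose tangent vectors are the holomorphic sections of $u^*\cT$. If $U$ is a compact region with no puncture on its boundary, then
\begin{equation}\label{eq:stokes}
\int_Uu^*\omega=\int_{\partial U}u^*\theta+\sum_{p_j\in U}d(v_j).
\end{equation}

\subsection{A local product structure}
A sequence of maps of type $P$ can form sphere bubbles inside $\D$. We avoid these by regarding the maps as meromorphic maps to $\C^m$.

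Let $\Delta$ be a closed disc centred at $0$ which contains $P$ in its interior. We consider either $P$ alone (put $t=1$), or the family $tP$ for $|t|<1$, whose punctures collide at $t=0$. Put $h_t=\prod_j(z-tp_j)$ and fix $e\ge\max d(v_j)$. Let $\cA$ be the Banach algebra of holomorphic functions of class $W^{2,2}$ on $\Delta$, and set
\[
\cH=\{(t,u):\ h_t^eu\in\cA^m,\ \ u(z)\in X\text{ whenever }h_t(z)\ne0\}.
\]
In the coordinates $(t,h_t^eu)$ this is a closed analytic subset of a Banach manifold. It is divided into finitely many \emph{type loci}, according to whether $t=0$ and to the contact vectors of $u$ at the zeros of $h_t$.

\begin{lem}\label{lem:local}
Every point of $\cH$ has a neighbourhood isomorphic to $Z\times\fB$, where $Z$ is a finite-dimensional complex analytic set and $\fB$ is a ball in $\cA^n$. The function $t$ is pulled back from $Z$, and each type locus has the form $Z'\times\fB$ with $Z'$ constructible.
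\end{lem}

\begin{proof}
Let the point be $(t_0,u_0)$. Choose polynomial vector fields $\xi_1,\dots,\xi_n$ on $\C^m$ which are tangent to $X$ and independent along $u_0(\partial\Delta)$. Choose polynomials $F=(F_1,\dots,F_{m-n})$ which vanish on $X$ and have independent differentials along this curve. General choices work, because degeneracy has real codimension two.

For small $b\in\cA^n$, let $(b\cdot u)(z)$ be the image of $u(z)$ under the time-one flow of $h_t(z)^k\sum b_i(z)\xi_i$. The $r$th term in the Lie series for the flow of $\sum a_i\xi_i$ is homogeneous of degree $r$ in $a$, has degree $O(r)$ in the coordinates of $\C^m$, and has coefficients of total size at most $C^r$. So for large $k$ the series converges in $h_t^{-e}\cA^m$, and $b\cdot u$ depends holomorphically on $(t,u,b)$. Moreover $b\cdot u-u$ is divisible by as high a power of $h_t$ as we wish. This operation preserves $\cH$ and has inverse $-b$. The type of $u$ is determined by algebraic conditions on a jet of bounded order of $h_t^eu$ at the zeros of $h_t$. So the type loci are constructible and are preserved.

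For $z\in\partial\Delta$ let $\lambda(z)\colon\C^m\to\C^n$ be a left inverse of the frame $\xi_i(u_0(z))$. Let $\Pi_+$ be the projection to non-negative Fourier modes, and put
\[
\Pi(t,u)=\Pi_+\big(h_t^{-k}\lambda\,(u-u_0)|_{\partial\Delta}\big)\in\cA^n .
\]
The derivative of $b\mapsto\Pi(t_0,b\cdot u_0)$ at $0$ is the identity. By the implicit function theorem, $(u,b)\mapsto b\cdot u$ locally identifies $Z\times\fB$ with $\cH$, where $Z=\cH\cap\Pi^{-1}(0)$.

Finally, $Z$ lies in the zero set of $\big(\Pi,\Pi_+(F(u)|_{\partial\Delta})\big)$. The derivative of this map in $u$ is a Toeplitz operator with invertible matrix symbol, so it is Fredholm. Thus $Z$ lies in a finite-dimensional complex submanifold, in which it is cut out by holomorphic functions.
\end{proof}

For fixed $t$, a type locus is a Banach manifold on which $\Pi$ is a submersion. So $Z'_t$ is a manifold. Its dimension is the codimension of $h_t^k\sum\cA\,\xi_i$ in the space of sections of $u^*\cT$, that is,
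\begin{equation}\label{eq:dim}
\dim_uZ'_t=\#\big\{\text{zeros in $\Delta$ of the section }h_t^{nk}\,\xi_1\wedge\dots\wedge\xi_n\text{ of }\textstyle\bigwedge^nu^*\cT\big\}.
\end{equation}

\subsection{Compactness and transversality}
Let $\DD$ be the closed unit disc and $P$ a configuration in its interior. We study maps $u\colon(\DD,\partial\DD)\to(M,Q)$ of type $P$ which solve
\begin{equation}\label{eq:cr}
\bar\partial u=\nu(z,u).
\end{equation}
The complex structure is the integrable one. The inhomogeneous term $\nu$ vanishes for $z$ near the punctures, and for $u$ outside a fixed compact neighbourhood of $Q$ in $X$. The linearization is a Cauchy--Riemann operator on the bundle pair $(u^*\cT,u^*TQ)$. Its index is $n+\mu$, where $\mu$ is the Maslov index of this pair. Let $\cM_\mu(P)$ be the space of solutions with Maslov index $\mu$, and put $\cM(P)=\cM_0(P)$.

\begin{lem}\label{lem:compact}
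Consider a sequence of solutions with fixed labels, whose inhomogeneous terms converge and whose punctures converge to interior points, possibly colliding. Away from the limiting punctures, a subsequence converges in $C^\infty_{loc}$ to a solution $u$ with values in $X$. At a limiting puncture $p$, the contact vector $w$ of $u$ satisfies $d(w)\le\sum_{p_j\to p}d(v_j)$. If equality holds, the convergence is uniform near $p$.
\end{lem}

\begin{proof}
By \eqref{eq:stokes} and exactness the area is constant, so Gromov compactness in $M$ applies. The principal component $u$ of the limit has boundary on $Q$. It therefore meets $\D$ at finitely many interior points, near which it is holomorphic. Let $z_0\in\DD$ be any point and $w$ the contact vector of $u$ there, possibly zero. Apply \eqref{eq:stokes} on a small disc or half-disc around $z_0$, to the sequence and to $u$. The boundary integrals converge, because $\theta|_Q$ is exact. So the area lost to bubbles at $z_0$ is $\sum_{p_j\to z_0}d(v_j)-d(w)$. This number is non-negative, and it vanishes only if there is no bubble at $z_0$. If no puncture tends to $z_0$, it follows that $w=0$ and that there is no bubble.
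\end{proof}

A solution $u$ lies in the \emph{frontier} of $\cM_\mu(P)$ if it does not have type $P$, but is a limit, on discs around the punctures, of holomorphic maps of type $P$ which give Maslov index $\mu$ when patched into $u$. We define the frontier of the family $\bigcup_{t\ne0}\cM_\mu(tP)$ in the same way, using one disc which contains all the punctures. It includes the limits at $t=0$. By Lemma \ref{lem:compact}, the frontier contains every new limit point.

\begin{prop}\label{prop:codim}
For generic $\nu$, the space $\cM_\mu(P)$ is a manifold of the expected dimension, and its frontier lies in countably many manifolds of dimension at least two less. The same holds for $\bigcup_{t\ne0}\cM_\mu(tP)$, after imposing a constraint $u(1)=x$, and in generic finite-dimensional families.
\end{prop}

\begin{proof}
Remove the discs around the punctures to get a connected surface $\Sigma$. For each disc, cover $\cH$ by countably many charts $Z\times\fB$, and choose Whitney stratifications of the sets $Z$ compatible with the type loci. Let $S$ be a product of strata, one for each disc. Consider $W^{2,2}$ solutions of \eqref{eq:cr} on $\Sigma$ which send $\partial\DD$ to $Q$ and agree on the inner circles with an element of $S\times\prod\fB$.

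First freeze the coordinate in $S$. The linearized condition on an inner circle says that a section extends holomorphically in a certain frame, close to $h_t^k\xi_i$. So the linearized problem is a Cauchy--Riemann problem on $\DD$, for the bundle obtained by clutching with these frames. It is Fredholm, with locally constant index $c$. The full problem therefore has index $c+2\dim_\C S$.

Every solution maps a collar of $\partial\DD$ close to $Q$, where $\nu$ can be varied freely. By unique continuation and the Sard--Smale theorem, these countably many problems are all regular for generic $\nu$. A point of the frontier lies in a stratum $S$ in the boundary of another stratum $S'$, which consists of maps of the prescribed type and whose index is the expected dimension. Since $\dim_\C S<\dim_\C S'$, the claim follows.

Point constraints and parameters are treated as usual. If the punctures move without colliding, we fix them by diffeomorphisms which are translations on the small discs, and let the complex structure of $\Sigma$ vary.
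\end{proof}

\section{Disc counts and their traces}

\subsection{The definition}
Fix a line bundle $\cL$ on $M$. It will be trivial except in the proof of Theorem \ref{i:torus}. We assume that
\begin{equation}\label{eq:pi2}
w_2(Q)\text{ and }c_1(\cL)\text{ vanish on }\pi_2(Q).
\end{equation}
This is automatic when $Q$ is aspherical. Let $\hat Q\to Q$ be the fibre product of the oriented frame bundle of $TQ\oplus\R^2$ and the unit circle bundle of $\cL$. By \eqref{eq:pi2}, the group $\hat\pi=\pi_1(\hat Q)$ is a central extension of $\pi$ by $\Z/2\times\Z$. Call the generators of the two factors $\epsilon$ and $q$, and put
\[
\Lambda=\Z[\hat\pi]/(1+\epsilon)=\bigoplus_{g\in\pi}\Lambda_g .
\]
Each $\Lambda_g$ is free of rank one over $\Lambda_1=\Z[q^{\pm1}]$. Let $\tau\colon\Lambda\to\Lambda_1$ be the projection. When $\cL$ is trivial we omit the circle bundle and $q$. If $Q$ is also spin, then a spin structure identifies $\Lambda$ with $\Z[\pi]$.

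Fix a base point of $\hat Q$ over $x\in Q$, and let $u\in\cM(P)$ be a regular disc with $u(1)=x$. The bundle $u^*\cL$ is trivial, and this lifts the boundary loop to the circle bundle. Choose also a lift of the loop to the frame bundle. It orients the linearized operator, and the other homotopy class of lifts gives the opposite orientation \cite[\S8.1]{FOOO}. So the product of the sign of $u$ and the class of the lifted loop is a well-defined element of $\Lambda$, the \emph{weight} of $u$. We normalize $q$ so that a disc with very small boundary, which closes up to a class $\beta$, has weight $\pm q^{c_1(\cL)\cdot\beta}$.

\begin{defn}
For generic $\nu$, let $W(P)\in\Lambda$ be the sum of the weights of the discs $u\in\cM(P)$ with $u(1)=x$. Write $W_v$ when $P$ is one puncture with label $v$, and put $W_0=W(\emptyset)=1$.
\end{defn}

The sum is finite by Lemma \ref{lem:compact} and Proposition \ref{prop:codim}.

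\begin{prop}\label{prop:mult}
The element $W(P)$ is central, depends only on the labels, and equals $\prod_jW_{v_j}$.
\end{prop}

\begin{proof}
In a generic one-parameter family the frontier is still empty. So $W(P)$ does not change when we vary $\nu$, move the punctures, or transport the base point along a path in $\hat Q$. Taking the path to be a loop shows that $W(P)$ is central.

To compute $W(P\sqcup P')$, degenerate the domain to a disc with three boundary points. One of them is the marked point. At the other two we attach, at their points $1$, discs carrying $P$ and $P'$. Choose $\nu$ to vanish near the nodes and on the middle disc. By exactness the middle disc is constant, so both outer discs pass through $x$. Their Maslov indices, measured as in the definition of the frontier, add up to zero. By Proposition \ref{prop:codim}, both are zero and neither disc lies in a frontier. The proof of Lemma \ref{lem:compact} excludes any further degeneration. Gluing at boundary nodes, which respects orientations \cite[Chapter 8]{FOOO}, gives $W(P\sqcup P')=W(P)W(P')$.
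\end{proof}

\subsection{Rational curves through a general point}
For a configuration $P\subset\C$ and $x\in X$, let $\cR(P,x)$ be the set of holomorphic maps $f\colon\PP^1\to M$ of type $P$ with $f(\infty)=x$ and $\deg f^*\cT=0$. We need to know that these curves do not degenerate when $x$ is general.

Call an algebraic map $f\colon\PP^1\setminus P\to X$ \emph{limiting} if the following holds for some disc $\Delta$ of integer radius with $P$ in its interior. The restriction $f|_\Delta$ is a limit in $\cH$ of maps of type $P$, and $\cT$ has degree zero on the spheres obtained by patching these maps into $f$.

\begin{lem}\label{lem:general}
There is a countable union of locally closed complex submanifolds of $X$, of dimension less than $n$, with the following property. If $f$ is limiting and $f(\infty)$ lies outside this union, then $f$ has type $P$ and $f^*\cT$ is trivial.
\end{lem}

\begin{proof}
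Fix $\Delta$. In a chart $Z\times\fB$, formula \eqref{eq:dim} shows that the degree condition selects the components of the type $P$ locus of one particular dimension. Let $Z'\subset Z$ be their union. Then $f$ is limiting if and only if its $Z$-coordinate lies in $\overline{Z'}$. So the limiting maps form an analytic subset of the finite-dimensional variety of maps with poles of order at most $e$. Divide this subset into countably many connected manifolds, on each of which the type of $f$ and the rank of $f\mapsto f(\infty)$ are constant. Discard the images of those on which the rank is less than $n$.

Any remaining manifold contains a family $f_y$, with $y$ in a ball in $\C^n$, such that $y\mapsto f_y(\infty)$ is a local isomorphism. After moving the centre of the ball and shrinking it, there is a holomorphic family $F(s,y)\in\cH$ such that $F(0,y)=f_y|_\Delta$ and $F(s,y)\in Z'\times\fB$ for small $s\ne0$. To see this, resolve $\overline{Z'}$ so that the preimage of the complement of $Z'$ lies in a normal crossings divisor. Near a general $y$, the family lifts into one stratum of the resolution. Now add $s$ to each local coordinate which defines a branch of the divisor.

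Choose a circle in $\Delta$ which surrounds $P$ and on which $\partial_{y_1}f\wedge\dots\wedge\partial_{y_n}f$ does not vanish. For small $s\ne0$, use $\partial_{y_1}F\wedge\dots\wedge\partial_{y_n}F$ inside the circle and the corresponding section for $f$ outside it. These patch to a section of $\bigwedge^n\cT$ over a sphere of degree zero, and all its zeros are positive. Hence it has none. So inside the circle the $\partial_{y_i}F$ form a frame of $F^*\cT$, and
\[
\partial_sF=\sum_i\eta_i(z,s,y)\,\partial_{y_i}F\qquad(s\ne0)
\]
with $\eta$ holomorphic. On the circle, $\eta$ stays bounded as $s\to0$. By the maximum principle it is bounded inside, so it extends holomorphically over $s=0$.

Solve $\partial_s\psi=-\eta(z,s,\psi)$ with $\psi(z,0)=y$. Then $F(s,\psi(z,s))(z)$ is independent of $s$, so it equals $f_y(z)$. For $s\ne0$, the pullback of $D_i$ under $(z,y)\mapsto F(s,y)(z)$ is $\sum_j(v_j)_i\{z=p_j\}$. Therefore $f_y$ has type $P$, and so does every map $f$ in the same manifold. The bundle $f^*\cT$ has degree zero and is globally generated at $\infty$, so it is trivial.
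\end{proof}

\subsection{The trace formula}
An \emph{affine line} in $X$ is the image of a non-constant morphism $\C\to X$. If $X$ is not covered by affine lines, then they all lie in a countable union of proper subvarieties.

\begin{thm}\label{thm:trace}
Suppose that $X$ is not covered by affine lines, and that $Q$ is essential and satisfies \eqref{eq:pi2}. For every configuration $P\subset\C$, with labels $v_1,\dots,v_k$, and for general $x\in X$,
\[
\tau(W_{v_1}\cdots W_{v_k})=\sum_{f\in\cR(P,x)}q^{\deg f^*\cL}.
\]
\end{thm}

The idea is to let all the punctures collide at the centre of the disc. The limit has a circle symmetry. Because $Q$ is essential, the count localizes at the constant discs, where it becomes a count of spheres.

\begin{proof}
The right-hand side is constant for $x$ in a Zariski open set. After a small Hamiltonian isotopy, we may assume that $Q$ is real analytic on some open subset. A complex submanifold of dimension less than $n$ meets $Q$ in a nowhere dense set. So we can choose a point $x$ in the analytic part of $Q$ which lies in the Zariski open set, lies on no affine line, and avoids the union in Lemma \ref{lem:general}. Choose holomorphic coordinates $y$ centred at $x$ in which $Q=\R^n$.

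\smallskip
\emph{Step 1: discs with small boundary.} Let $t_i\ge0$ tend to $0$. Let $u_i\colon(\DD,\partial\DD)\to(M,Q)$ be holomorphic discs such that $h_{t_i}^eu_i$ has no poles and $u_i|_{\partial\DD}\to x$ uniformly. With $J=ek$, write
\[
u_i=g_i+h_{t_i}^{-e}\sum_{j=1}^Ja_{ij}z^{J-j},
\]
where $g_i$ has no poles. Then $g_i\to x$ uniformly and $a_{ij}\to0$. Put $\rho_i=\max_j|a_{ij}|^{1/j}$. Suppose that $\rho_i>0$ and $t_i/\rho_i\to0$ along a subsequence. Then a subsequence of $u_i(\rho_i\zeta)$ converges to a non-constant map $x+\sum a_j\zeta^{-j}$ with values in $X$. This is an affine line through $x$, which is impossible. Hence $\rho_i\le Ct_i$ for large $i$. There are two consequences.
\begin{enumerate}
\item[(a)] If all $t_i=0$, then for large $i$ the disc $u_i$ lies in $X$, and so it is constant.
\item[(b)] If all $t_i>0$, then a subsequence of $u_i(t_i\zeta)$ converges to an algebraic map $f\colon\PP^1\setminus P\to X$ with $f(\infty)=x$. Moreover $|u_i(t_i\zeta)-x|\le o(1)+C'/|\zeta|$ for $C'\le|\zeta|\le1/t_i$.
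\end{enumerate}

\smallskip
\emph{Step 2: two equivariant classes.} Let $L_0Q$ be the space of contractible continuous loops in $Q$. We use rational \v Cech cohomology and write $H^*(BS^1)=\QQ[c]$. Since $Q$ is essential, its point class is pulled back from $B\pi$. The loop space of the universal cover of $Q$ is an $S^1$-equivariant principal $\pi$-bundle over $L_0Q$. So the class on $B\pi$ pulls back to a class $\alpha\in H^n_{S^1}(L_0Q)$. Non-equivariantly, $\alpha$ is dual to $\{\gamma(1)=x\}$. On the fixed locus it restricts to $[pt]\otimes1\in H^*(Q)\otimes\QQ[c]$.

Let $\cK\subset L_0Q$ be the set of contractible boundary loops of holomorphic discs which meet $\D$ at most at $0$, with contact $w$ satisfying $d(w)\le\sum d(v_j)$. It is compact and invariant, and it contains the constant loops. Put
\[
Y=\Big\{\gamma:\ |y\circ\gamma|<\varepsilon,\ \int_{S^1}y\circ\gamma=0\Big\}.
\]
By (a), we have $\overline Y\cap\cK=\{x\}$ for small $\varepsilon$. So $Y$ is closed in an invariant neighbourhood $G$ of $\cK$, and has an equivariant Thom class $\delta\in H^n_{S^1}(G)$. This class also restricts to $[pt]\otimes1$ on the fixed locus. By the localization theorem for the compact $S^1$-space $\cK$ \cite[Chapter III]{Hs}, there is an $r$ such that $c^r(\alpha-\delta)$ vanishes on $\cK$. By continuity of \v Cech cohomology we can shrink $G$ so that
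\begin{equation}\label{eq:loc}
c^r(\alpha-\delta)=0\quad\text{in }H^*\big((G\times S^{2r+1})/S^1\big).
\end{equation}

\smallskip
\emph{Step 3: localization.} Choose inhomogeneous terms $\nu_\sigma$ for $\sigma\in S^{2r+1}$, supported in $|z|\ge1/2$ and equivariant under simultaneous rotation of $z$ and $\sigma$. The action on the sphere is free, so Proposition \ref{prop:codim} holds for a generic such family. Fix $j\in\Z$. Let $\cZ$ be the space of triples $(t,\sigma,u)$, where $0<|t|<t_1$ and $u\in\cM(tP)$ solves the equation for $\nu_\sigma$, has contractible boundary, and closes up to a sphere of $\cL$-degree $j$. The spin structure of the universal cover of $Q$ orients $\cZ$.

If $t_1$ and the $\nu_\sigma$ are small, then Lemma \ref{lem:compact} shows that all boundary loops of the closure $\overline\cZ$ lie in $G$, and that $\overline\cZ$ is proper over $\{|t|<t_1\}$. The circle acts freely, by rotating $t$, $\sigma$ and $u$. The manifold $\cZ/S^1$ has dimension $n+2r+2$. Its complement in $\overline\cZ/S^1$, which includes the locus $t=0$, has covering dimension at most $n+2r$ by Proposition \ref{prop:codim}. So $\overline\cZ/S^1$ has a fundamental class, which pairs with compactly supported cohomology.

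Let $\mathrm{Th}$ be the equivariant Thom class of the $t$-plane. The class $c^r$ is dual to a point $[\sigma_0]\in\C\PP^r$, and over this point $\mathrm{Th}$ is dual to any small real value $t=t_0>0$. Hence $\langle\alpha c^r\,\mathrm{Th},[\overline\cZ/S^1]\rangle$ counts the discs with parameters $(t_0,\sigma_0)$ and $u(1)=x$. This is the coefficient of $q^j$ in $\tau(W(t_0P))$. By \eqref{eq:loc} we may replace $\alpha$ by $\delta$. So the same coefficient is the signed number of such discs with boundary in $Y$. In computing it, we may fix $t_0$ first and then take $\nu$ as small as we like.

\smallskip
\emph{Step 4: the local count.} Call a holomorphic disc a \emph{$t$-disc} if it is a limit, as $\nu\to0$, of elements of $\cM(tP)$ with boundary in $Y$. For any sequence of $t_i$-discs with $t_i\to0$, the boundary loops converge to the point $x$, since $\overline Y\cap\cK=\{x\}$. The map $f$ given by (b) is limiting. By Lemma \ref{lem:general} it lies in $\cR(P,x)$ and $f^*\cT$ is trivial. No area is lost at the punctures, so the $t_i$-discs have type $t_iP$ for large $i$.

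Conversely, fix $f\in\cR(P,x)$ and a large radius $\rho$. For a map $g$ of type $P$ on $\{|\zeta|\le\rho\}$ close to $f$, write $y\circ g=\sum b_j\zeta^j$ on the boundary circle. Then $g(z/t)$ extends to a holomorphic disc with boundary in $Y$, lying in the coordinate chart for $|z|\ge t\rho$, if and only if
\[
b_0=0,\qquad b_j=t^{2j}\,\overline{b_{-j}}\quad(j\ge1).
\]
These equations depend smoothly on $t$. At $t=0$ they say that $g$ extends over $\infty$ with value $x$. Their linearization at $f$ is complex linear, and it is invertible because $f^*\cT(-\infty)$ has no cohomology. So for small $t$ there is exactly one solution near $f$, and it is regular. Its linearized operator is glued from a complex linear operator on the sphere and the operator of the constant disc. By the definition of the orientation, its sign is $+1$.

Thus for small $t_0$ the $t_0$-discs are regular and positive, and correspond bijectively to $\cR(P,x)$. They persist uniquely for small $\nu$. Together with Step 3 and Proposition \ref{prop:mult}, this proves the formula.
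\end{proof}

Under the hypotheses of the theorem, write $N(v_1,\dots,v_k)=\#\cR(P,x)$ for general $x$, omitting any zero labels. The theorem shows that this number is the same for \emph{every} position of the punctures.

\begin{cor}\label{cor:cong}
Let $p$ be prime, let $\mathbf v$ be a list of labels, and let $\mathbf v^{(p)}$ be the list in which each entry is repeated $p$ times. Then, modulo $p$,
\[
N(w,\mathbf v^{(p)})\equiv\begin{cases}N(w/p,\mathbf v)&\text{if }w\in pB(\Z),\\0&\text{otherwise.}\end{cases}
\]
\end{cor}

\begin{proof}
Place $w$ at $0$, and place the copies of each entry of $\mathbf v$ along an orbit of the group of $p$th roots of unity. This group acts on $\cR(P,x)$. Its fixed points are the maps of the form $f(z^p)$.
\end{proof}

\section{The mirror algebra}

In this section $(M,\D)$ is log Calabi--Yau and $\cL$ is trivial. Then $X$ is not covered by affine lines. Indeed, for a general member $f$ of a covering family, $f^*\cT$ would be generically globally generated and would receive a non-zero map from $T_{\PP^1}(-\log\infty)=\mathcal O(1)$. This is impossible for a bundle of degree zero.

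\subsection{Colliding two poles}\label{sec:collide}

\begin{prop}\label{prop:collide}
There are integers $c_{ab}^w$ such that $W_aW_b=\sum_wc_{ab}^wW_w$. If $a+b\in B(\Z)$ then $c_{ab}^{a+b}=1$. Every other non-zero term has $d(w)<d(a)+d(b)$.
\end{prop}

\begin{proof}
Let $P$ have two punctures, labelled $a$ and $b$, and consider a chart $Z\times\fB$ for the family $tP$ at $t=0$. The volume form trivializes $\bigwedge^n\cT$. So the number \eqref{eq:dim} is a winding number on $\partial\Delta$, and has the same value $r$ for all type loci in the chart. For the same reason, the Maslov index of a disc depends only on its boundary loop.

Let $Z'$ be the locus of type $tP$ with $t\ne0$, and let $Z_w$ be the locus where $t=0$ and the contact is $w$. The divisor of $t$ on $\overline{Z'}$ is an $r$-dimensional cycle, hence a combination of the closures of the components of the $Z_w$. Its multiplicity at a general $u\in Z_w$ does not depend on the chart. Indeed, it is the number of points near $u$ in which the maps of type $tP$, for small general $t$, meet a complex submanifold through $u$ complementary to the maps of contact $w$. The maps of contact $w$ form a connected manifold: one can shrink $u(z)$ to $u(sz)$, and the corresponding open stratum of $M$ is connected. So the multiplicity is a single integer $c_{ab}^w$.

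Choose $\nu$ generic. As $t\to0$, the discs counted by $W(tP)=W_aW_b$ accumulate only at discs counted by the $W_w$ with $d(w)\le d(a)+d(b)$. By the proof of Proposition \ref{prop:codim}, each such disc $u_0$ lies in a stratum of dimension $r$, near which $Z\cap\{t=0\}=Z_w$. Apply the implicit function theorem to the problem in that proof, with the point of $Z$ as a parameter. Near $u_0$ it reduces the equations to a continuous map $Z\times V\to V'$, where $V$ is a neighbourhood of $0$ in the kernel of the frozen problem and $V'$ is its cokernel. The orientation of a solution comes from that of the frozen problem and the complex orientation of its type locus.

The signed number of solutions near $u_0$ with parameter $t$ is the local degree of this map on the cycle $\overline{Z'}_t\times V$. The cycles for different $t$ are homologous, so this equals the degree on $c_{ab}^w[Z_w\times V]$. That degree is $c_{ab}^w$ times the sign of $u_0$. The boundary loops are close to that of $u_0$, so the formula follows.

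If $c_{ab}^w\ne0$ and $d(w)=d(a)+d(b)$, then the maps converge uniformly in $M$, so $w=a+b$. Conversely, near a map of contact $a+b$, the maps of type $tP$ have components $(z-tp_1)^{a_i}(z-tp_2)^{b_i}e^{g_i(z)}$. Their closure is a manifold on which $t$ is a submersion, so the multiplicity is $1$.
\end{proof}

\subsection{Existence of rational curves}
We use two facts about a projective simple normal crossings pair with $K_M+\D\sim0$ and a zero-dimensional stratum. Every stratum contains a zero-dimensional stratum, and $\D$ is connected if $n\ge2$ \cite[Theorem 4.40 and Proposition 4.37]{Ko}. Call a non-constant map $f\colon\PP^1\to M$ \emph{log free} if its image meets $M\setminus\D$ and $f^*\cT$ is trivial. Such a map deforms, keeping its type, so as to send a chosen non-puncture to a general point.

\begin{prop}\label{prop:exist}
Every log Calabi--Yau pair has a log free curve. If the boundary is maximal, then every $v\in B(\Z)\setminus\{0\}$ is a contact vector of a log free curve.
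\end{prop}

\begin{proof}
For the induction we allow any projective pair with $K_M+\D\sim0$ and $\D\ne0$, whether or not the complement is affine.

\smallskip
\emph{A first curve.} The variety $M$ is uniruled \cite{MM}. Fix a very general point $x$, so that all rational curves through $x$ are free and no affine line in $M\setminus\D$ passes through $x$. Consider a component of the space of non-constant maps $f$ with $f(\infty)=x$ of the least possible degree. It is smooth of dimension $-K_M\cdot f=\D\cdot f$. The map $f\mapsto(f^*D_i)_i$ goes to a space of divisors of the same dimension. We claim that its fibres are finite.

Otherwise we get a rational map $\Gamma\times\PP^1\dashrightarrow M$, with $\Gamma$ a complete curve, along which these divisors are constant. By the rigidity lemma it is undefined at some point $(\gamma,\infty)$. Resolve it to a morphism $\phi$. Over $(\gamma,\infty)$ there is a component $C$ whose image is a curve through $x$. By minimality, all other components of the fibre over $\gamma$ are contracted. They form several connected pieces attached to $C$, and only one piece meets the horizontal part of $\phi^*\D$. If another piece mapped to $\D$, then the part of $\phi^*\D$ supported on it would have square zero, contradicting negative definiteness. So $C$ meets $\D$ in at most one point. This gives an affine line through $x$, and proves the claim.

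At a general $f$, the differential of $f\mapsto(f^*D_i)_i$ is therefore injective. Its kernel contains $H^0(f^*\cT(-\infty))$. Since $f^*\cT$ has degree zero, it is trivial.

\smallskip
\emph{Deformations.} The equations of the $D_i$ define a smooth morphism $M\to[\mathbb A^\ell/\mathbb G_m^\ell]$ with relative tangent bundle $\cT$. This has the following standard consequence. Let $\mathcal C$ be a one-parameter family of genus zero nodal curves with central fibre $C_0$, and let $E_i$ be effective Cartier divisors on $\mathcal C$. Suppose that $\phi\colon C_0\to M$ pulls back each $\mathcal O(D_i)$, with its section, to $\mathcal O(E_i)|_{C_0}$ with its section. If $\phi^*\cT$ is trivial, then $H^1(\phi^*\cT)=0$, so $\phi$ extends to nearby fibres with $\phi^*D_i=E_i$. The pullback of $\cT$ remains trivial.

Taking $C_0$ smooth, we can split all the contacts of a log free curve into transverse intersections with the smooth locus of $\D$. Say that $D_i$ is \emph{reached} if some log free curve meets it in such a point. At least one component is reached.

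\smallskip
\emph{Induction.} Suppose that the boundary is maximal. We show by induction on $n$ that every component is reached. For $n=1$ the pair is $(\PP^1,0+\infty)$. For $n\ge2$, since $\D$ is connected, it suffices to show that if $D_1$ is reached and meets $D_2$, then $D_2$ is reached.

By induction there is a log free curve $g\colon C_2\to D_1$, for the induced boundary of $D_1$, which reaches $D_1\cap D_2$. The bundle $g^*\cT$ is an extension of a trivial bundle by $\mathcal O$, so it is trivial. Let $f\colon C_1\to M$ be a log free curve which reaches $D_1$. Its contact point moves freely in $D_1$, so we may assume that $g$ passes through that point. Put $\delta=D_1\cdot g$, and choose $s>\max(0,-\delta)$. Replace $f$ by a cover, so that the contact has order $s$.

Join $C_1$ and $C_2$ at this point, and smooth the node with smooth total space. Let $E_1$ be the sum of $sC_2$ and a horizontal divisor. We take the horizontal divisor to meet $C_1$ in the rest of $f^*D_1$, and $C_2$ in $s+\delta$ general points. Then $E_1\cdot C_2=\delta$. For $i\ne1$ let $E_i$ be a horizontal divisor which extends $f^*D_i+g^*D_i$. The hypotheses above hold, and the smoothed curve reaches $D_2$.

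Finally, given $v$, blow up strata until the primitive vector on the ray of $v$ corresponds to a boundary component. The new log tangent bundle is the pullback of $\cT$. A suitable cover of a curve which reaches that component has contact $v$.
\end{proof}

\subsection{Theta functions}\label{sec:theta}
From now on in this section the boundary is maximal. By the two facts from \cite{Ko}, applied to the strata, the pair satisfies \cite[Assumptions 1.1]{GS2}. We use the following three results.

\smallskip
\noindent(1) \emph{The algebra} \cite{GS1}. There is a commutative $\QQ$-algebra $R$ with basis $\{\vartheta_v\}_{v\in B(\Z)}$, unit $\vartheta_0$, and product
\[
\vartheta_a\vartheta_b=\sum_{w,\beta}\alpha^w_{ab}(\beta)\,\vartheta_w .
\]
Here $\beta$ runs over the effective curve classes with $(D_i\cdot\beta)_i=a+b-w$. The sum is finite because $A$ is ample. Let $\tr\colon R\to\QQ$ be the coefficient of $\vartheta_0$.

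\smallskip
\noindent(2) \emph{Broken lines} (\cite[Theorem 6.1]{GS2} and \cite[Theorem 3.24]{GHS}). Fix a bound on $A\cdot\beta$. There is then a finite set of \emph{walls}, which are closed polyhedral cones of dimension $n-1$ in $B$. We include the codimension one cones of $B$ among them. Each wall carries a polynomial with rational coefficients. A broken line is a piecewise linear path in $B$ which comes from infinity and crosses walls transversely. Each segment has an exponent $\mathsf m\in\Z^\ell$ and velocity $-\mathsf m$. At a wall, the line picks up a term of a power of the wall polynomial and an effective class $\beta'$, and $\mathsf m$ changes by $-(D_i\cdot\beta')_i$.

The number $\alpha^w_{ab}(\beta)$ is the sum of the products of the coefficients picked up by pairs of broken lines with the following properties. Their initial exponents are $a$ and $b$, their total class is $\beta$, they end at a fixed general point near $w$, and their final exponents add up to $w$.

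\smallskip
\noindent(3) \emph{Traces} \cite[Theorems 1.1 and 1.5]{Jo}. For general $P$ and $x$, we have $\tr(\vartheta_{v_1}\cdots\vartheta_{v_k})=\#\cR(P,x)$.

\begin{lem}\label{lem:top}
Fix $u,w\in B(\Z)$ with $u\ne0$. For all sufficiently large primes $p$,
\[
\vartheta_w\vartheta_{(p-1)u}=\delta_{wu}\,\vartheta_{pu}+\sum_{v\notin pB(\Z)}e_v\vartheta_v+\big(\text{terms with }d(v)<p\,d(u)\big),\qquad e_v\in\Z_{(p)}.
\]
\end{lem}

\begin{proof}
A term $\vartheta_v$ with $d(v)\ge p\,d(u)$ comes from classes with $A\cdot\beta\le d(w)-d(u)$. This bound does not depend on $p$. So only finitely many primes occur in the denominators of such terms. Also $v-pu$ is bounded, so for large $p$ the only such $v$ divisible by $p$ is $pu$.

Consider a pair of broken lines contributing to $\vartheta_{pu}$, with endpoint very close to $pu$. Every exponent of the line with initial exponent $(p-1)u$ is $(p-1)u+O(1)$. Tracing this line backwards, we see that it stays within an angle $O(1/p)$ of the ray through $u$. For large $p$, every wall which meets this narrow cone contains $u$. The initial segment is parallel to $u$, so it cannot cross such a wall transversely. Hence this line is straight, and the other line has final exponent $u$. Traced backwards, its last segment also crosses no wall. So $w=u$, and in that case there is exactly one pair, with coefficient $1$.
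\end{proof}

\subsection{Injectivity}\label{sec:inj}

\begin{thm}\label{thm:embed}
Let $(M,\D)$ be log Calabi--Yau with maximal boundary. Let $Q$ be essential, and suppose that $w_2(Q)$ vanishes on $\pi_2(Q)$. Then $\vartheta_v\mapsto W_v$ is an injective ring homomorphism from $R$ to the centre of $\Lambda\otimes\QQ$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:trace} and (3),
\begin{equation}\label{eq:traces}
\tr(\vartheta_{v_1}\cdots\vartheta_{v_k})=N(v_1,\dots,v_k)=\tau(W_{v_1}\cdots W_{v_k}).
\end{equation}
Let $I=\{f\in R:\tr(fR)=0\}$, and let $\bar\vartheta_v$ be the image of $\vartheta_v$ in $R/I$. By \eqref{eq:traces}, every polynomial relation among the $W_v$ holds among the $\bar\vartheta_v$. In particular $\bar\vartheta_a\bar\vartheta_b=\sum c_{ab}^w\bar\vartheta_w$. It suffices to prove that the $\bar\vartheta_v$ are linearly independent. For then $I=0$, the $W_v$ are linearly independent, and the $c_{ab}^w$ are the structure constants of $R$.

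Let $F_s$ be the $\Z$-span of the $\bar\vartheta_v$ with $d(v)\le s$, and let $F=\bigcup F_s$. By Proposition \ref{prop:collide}, $F$ is a filtered ring, and its associated graded ring is generated by the $\ell$ elements which correspond to the $D_i$. The graded ring is thus Noetherian, so one integer kills its torsion. Hence for all large primes $p$ and all $s$,
\begin{equation}\label{eq:sat}
(F\otimes\Z_{(p)})\cap(F_s\otimes\QQ)=F_s\otimes\Z_{(p)}.
\end{equation}

Order $B(\Z)$ totally, so that $d$ is non-decreasing. Suppose that the $\bar\vartheta_v$ are dependent, and let $w$ be the first element for which there is a relation
\[
\bar\vartheta_w=\sum_{u<w}c_u\bar\vartheta_u .
\]
By Proposition \ref{prop:exist} and \eqref{eq:traces}, no $\bar\vartheta_v$ vanishes. So some $c_u$ is non-zero; fix such a $u$. Taking traces gives $c_0=0$, so $u\ne0$. Multiply the relation by $\bar\vartheta_{(p-1)u}$, with $p$ a large prime. Lemma \ref{lem:top} gives
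\[
c_u\bar\vartheta_{pu}=\sum_{v\notin pB(\Z)}e_v\bar\vartheta_v+f,\qquad e_v\in\Z_{(p)},\quad f\in F_{p\,d(u)-1}\otimes\QQ .
\]
By \eqref{eq:sat} we can write $f=\sum e'_v\bar\vartheta_v$, with $e'_v\in\Z_{(p)}$ and $d(v)<p\,d(u)$. For a list $\mathbf v=(v_1,\dots,v_k)$, multiply by $(\bar\vartheta_{v_1}\cdots\bar\vartheta_{v_k})^p$ and take the trace. Corollary \ref{cor:cong} gives
\[
c_u\,N(u,\mathbf v)\equiv\sum_{d(u')<d(u)}e'_{pu'}\,N(u',\mathbf v)\pmod p\qquad\text{for all }\mathbf v .
\]
By the choice of $w$, the finitely many integer-valued functions $N(u',\cdot)$ with $u'<w$ are linearly independent over $\QQ$. They remain independent modulo every large prime. This is a contradiction.
\end{proof}

\section{Applications to embedding problems}

\subsection{Central elements and growth}
The \emph{support} of an element of $\Lambda$ is the finite set of $g\in\pi$ at which it has a non-zero component.

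\begin{lem}\label{lem:growth}
Let $\mathbf k$ be a field and let $U_1,\dots,U_n\in\Lambda\otimes\mathbf k$. Suppose that the monomials $U_1^{a_1}\cdots U_n^{a_n}$ are linearly independent over $\Lambda_1\otimes\mathbf k$. Let $H\subset\pi$ be the subgroup generated by the supports of the $U_i$.
\begin{enumerate}
\item If $H$ is virtually abelian, then it has rank at least $n$.
\item If the $U_i$ are central, then $H$ contains a copy of $\Z^n$ which is central in a finite index subgroup of $\pi$.
\item If in addition $Q$ is aspherical, then $H$ has finite index and $Q$ is homeomorphic to a flat manifold.
\end{enumerate}
\end{lem}

\begin{proof}
The $L^n$ monomials with all $a_i<L$ are supported in a ball of radius $nL$ in $H$. If $H$ has rank $r$, this ball has $O(L^r)$ elements. This proves (1).

The support of a central element is finite and invariant under conjugation. So in (2) the centralizer $C$ of $H$ has finite index in $\pi$. The group $H\cap C$ is central in $C$ and has finite index in $H$. Now apply (1).

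In (3), the cover of $Q$ with fundamental group $\Z^n$ is an $n$-manifold with non-zero $n$th homology, so it is compact. Thus $\pi$ is torsion-free and virtually $\Z^n$, and so it is the fundamental group of a closed flat $n$-manifold. That manifold is homotopy equivalent to $Q$. It is homeomorphic to $Q$ by \cite{FH} for $n\ge5$, by \cite[\S11.5]{FQ} for $n=4$, by geometrization for $n=3$, and by the classification of surfaces for $n=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{i:flat}]
Let $v_1,\dots,v_n$ be the generators of a maximal cone of $B$. By Proposition \ref{prop:collide}, the monomial $\prod W_{v_i}^{a_i}$ is $W_{\sum a_iv_i}$ plus terms of lower degree. By Theorem \ref{thm:embed} these monomials are linearly independent, so Lemma \ref{lem:growth} applies. The subgroup $H$ is generated by loops of Maslov index zero and has finite index. So the Maslov class, taken with respect to the volume form, vanishes.
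\end{proof}

The same proof shows that $\pi$ contains a virtually central $\Z^n$ for every $Q$ as in Theorem \ref{thm:embed}.

\subsection{Varieties containing a torus}

\begin{proof}[Proof of Theorem \ref{i:torus}]
Let $x_1,\dots,x_n$ be the coordinates of the open torus. Consider the valuations given by the divisors $x_i=0$ and $x_i=\infty$ of $(\PP^1)^n$. None of them has a centre on $X$, since otherwise the orbits of the $i$th factor would extend to affine lines covering $X$. So, by blowing up at infinity, we can choose $(M,\D)$ such that these valuations are given by components $D_i^\pm$ of $\D$. Let $E$ be the closure in $M$ of $X\setminus(\C^*)^n$. It is a divisor, because the torus is affine. Take $\cL=\mathcal O(E)$, and let $W_i^\pm$ count discs which meet $D_i^\pm$ transversely. We claim that
\begin{equation}\label{eq:gram}
\tau\Big(\prod_i(W_i^+)^{a_i}\prod_i(W_i^-)^{b_i}\Big)\in\delta_{ab}+q\,\Z[q]\qquad(a,b\in\Z_{\ge0}^n).
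\end{equation}
By Theorem \ref{thm:trace}, the left-hand side is $\sum q^{E\cdot f}$, summed over $f\in\cR(P,x)$. Every exponent is non-negative. If $E\cdot f=0$, then $f$ misses $E$. In that case $x_i\circ f$ has simple zeros at the $a_i$ punctures labelled $D_i^+$, simple poles at the $b_i$ punctures labelled $D_i^-$, and no other zeros or poles. This forces $a=b$, and then $f$ is determined by $f(\infty)=x$.

Conversely, let $a=b$. The map defined by these rational functions meets the boundary of $(\PP^1)^n$ at general points of its components. Near those points $(\PP^1)^n$ is isomorphic to $M$, and $E$ is absent. So the map lies in $\cR(P,x)$ and misses $E$. This proves \eqref{eq:gram}.

By \eqref{eq:gram}, the monomials in the $W_i^+$ are linearly independent over $\QQ[q^{\pm1}]$. By Lemma \ref{lem:growth}, $Q$ is homeomorphic to a flat manifold. The elements of $\pi$ with finite conjugacy class form its translation lattice $\Z^n$, and this lattice contains the supports of the $W_i^\pm$.

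Suppose that the holonomy group $\pi/\Z^n$ is non-trivial. Choose $g\in\hat\pi$ whose image in it has prime order $p$. The sublattice $H\subset\Z^n$ fixed by $g$ has rank less than $n$. Let $U_i^\pm$ be the part of $W_i^\pm$ supported in $H$. Expand the left-hand side of \eqref{eq:gram} as a sum over tuples in $\Z^n$ with sum zero, where each tuple contributes the product of the corresponding components. Conjugation by $g$ permutes the tuples, in orbits of size $1$ or $p$. It does not change their contributions, because the $W_i^\pm$ and $\Lambda_1$ are central. So \eqref{eq:gram} holds modulo $p$ with $U_i^\pm$ in place of $W_i^\pm$.

The monomials in the $U_i^+$ are therefore linearly independent over $\mathbb F_p[q^{\pm1}]$. This contradicts Lemma \ref{lem:growth}(1). Hence $\pi=\Z^n$, and $Q$ is homeomorphic to $T^n$.
\end{proof}

\subsection{Lagrangians in affine threefolds}

\begin{proof}[Proof of Corollary \ref{i:three}]
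By geometrization, $Q$ has an aspherical prime summand. It maps onto that summand with degree one, so it is essential. It is also spin. Take $\cL$ trivial. In each of the three cases some $N(v_1,\dots,v_k)$ with non-zero labels and $k\ge1$ is positive, by Proposition \ref{prop:exist} or by the proof of \eqref{eq:gram}. On the other hand $\tau(W_{v_j})=N(v_j)=0$, because no affine line passes through a general point. By Theorem \ref{thm:trace}, some $W_{v_j}$ is non-zero, and its support does not contain the identity. So $\pi$ has a non-trivial finite conjugacy class.

A free product of an infinite group and a non-trivial group has no such class. Hence $Q$ is prime and aspherical, and it is Seifert fibred by \cite{HP}. This proves (1). Parts (2) and (3) now follow from Theorems \ref{i:flat} and \ref{i:torus}, since homeomorphic 3-manifolds are diffeomorphic.
\end{proof}

\end{document}
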